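\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Pro}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[Th]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\err}{\mathsf{err}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Stability of the diagonal interface]{Stability of the diagonal interface\\ of the quantum XXZ ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The XXZ ferromagnet has exactly known ground states with a flat interface orthogonal to the 11 or 111 direction. They are gapless, so the perturbation theory of gapped phases does not apply to them. We prove that in two and three dimensions, for every spin and every anisotropy $\Delta>1$, a flat interface survives small translation invariant perturbations of finite range that conserve the magnetization and preserve phase coexistence. The only further hypothesis is that an explicit periodic function of the interface height has a unique minimum. This holds for almost every perturbation, and the minimum selects the height. No sign condition is needed. The proof is a Peierls argument in which steps of the interface are located by weak measurements and then removed. Its spectral input is the Caputo--Martinelli gap estimate for the anisotropic exclusion process.
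\end{abstract}
\maketitle

\section{Introduction}

Alcaraz, Salinas and Wreszinski \cite{ASW} and Gottstein and Werner \cite{GW} found that the XXZ ferromagnet has ground states with an interface orthogonal to the main diagonal of the lattice. In dimension $d\ge2$ these states are gapless \cite{KN,Mat}. In a cylinder of width $R$ the gap is of order $R^{-2}$: the upper bound is in \cite{BCNS}, and Caputo and Martinelli proved the lower bound for spin $\frac12$ in \cite{CM1} and for every spin in \cite{CM2}. The motivation for those estimates was the stability of the interface. However, the existence of the interface rests on an exact identity, which a typical perturbation of the Hamiltonian destroys. A gap that closes does not allow one to apply stability theorems such as \cite{MZ}.

The known rigidity theorems for quantum interfaces, such as those for coordinate interfaces \cite{BCF} and for the Falicov--Kimball model \cite{DMN}, expand around a classical limit. In other models, arbitrarily weak quantum fluctuations destroy an interface even at zero temperature \cite{DK}. Here we show that the diagonal XXZ interface is stable under generic perturbations that conserve the magnetization. To our knowledge this is the first such result for these gapless states. In $d=2$ it produces a one--dimensional interface that quantum fluctuations do not roughen.

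\subsection{Setup}
Fix $d\in\{2,3\}$, $S\in\frac12\N$ and $\Delta=\frac12(q+q^{-1})$ with $q\in(0,1)$. We write a site of $\Z^d$ as $(y,z)$, where $y=(x_1,\dots,x_{d-1})$ is its \emph{column} and $z=x_1+\dots+x_d$ its \emph{level}. The bonds join $(y,z)$ to $(y',z+1)$, $y'\in\{y,y+e_1,\dots,y+e_{d-1}\}$. For sites $x,x'$ on levels $z,z+1$ set
\[
h_{x,x'}=S^2-\Delta^{-1}(S^1_xS^1_{x'}+S^2_xS^2_{x'})-S^3_xS^3_{x'}+S\sqrt{1-\Delta^{-2}}\,(S^3_{x'}-S^3_x)\ \ge0 ,
\]
and let $H_0$ be the formal sum of $h_{x,x'}$ over the bonds. The linear terms cancel in the bulk, so $H_0$ is the XXZ Hamiltonian.

We regard $\eta_x=S+S^3_x\in\{0,\dots,2S\}$ as a number of particles. Let $\Omega$ be the countable set of column configurations that are full for $z\ll0$ and empty for $z\gg0$. Define
\[
v(\zeta)=(1+|\zeta|^2)^{-S}\sum_{n=0}^{2S}\binom{2S}{n}^{1/2}\zeta^n|n\rangle,
\qquad \Psi(\zeta)=\bigotimes_{z\in\Z}v(q^z\zeta).
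\]
For $\zeta\ne0$, $\Psi(\zeta)$ is a unit vector of $\ell^2(\Omega)$, defined up to a phase. If every column is in the state $\Psi(\zeta)$, all the bond energies vanish. Writing $|\zeta|=q^{-\mu}$, this is a flat interface at \emph{height} $\mu\in\R$. We call $\theta_\mu$ the law on $\Omega$ of a column in this state.

\subsection{The perturbation and main result}
Let $\Phi$ be a self--adjoint operator supported in $Q_0\times\{0,\dots,l\}$, where $Q_0=\{0,\dots,l\}^{d-1}$ and $l\ge1$. Let $\Phi_x$ be its translates, $W_y=\sum_z\Phi_{(y,z)}$ and $W=\sum_yW_y$. Our first assumption is:
\begin{enumerate}[(A1)]
\item $\Phi$ commutes with the total $S^3$, and annihilates the completely full and the completely empty configuration.
\end{enumerate}
The second part of (A1) says that the two phases coexist. It can always be achieved by adding a constant and a uniform field. Let $V(\mu)$ be the expectation of $W_0$ in the flat interface at height $\mu$. This is a smooth function of period one. Our second assumption is:
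\begin{enumerate}[(A1)]\setcounter{enumi}{1}
\item $V$ attains its minimum $V_*$ at a single point $\mu_*$ of $[0,1)$.
\end{enumerate}
Recall that a state $\omega$ of the infinite system is a \emph{ground state} of $H$ if $\omega(A^*[H,A])\ge0$ for every local observable $A$.

\begin{Th}\label{main}
Assume {\rm (A1)} and {\rm (A2)}. For every $\delta_0>0$ there is $\e_0>0$ such that, for $0<\e\le\e_0$, the Hamiltonian $H_0+\e W$ has a ground state $\omega$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $\omega$ is invariant under the translations that preserve the level.
\item Almost surely under $\omega$, every column belongs to $\Omega$. In particular $\omega(S^3_{(y,z)})\to\mp S$ as $z\to\pm\infty$, uniformly in $y$.
\item The law of a column is within $\delta_0$ of $\theta_{\mu_*}$ in total variation.
\end{enumerate}
\end{Th}

The vertical translates of $\omega$ form an infinite family of distinct interface ground states. The theorem comes from a finite volume estimate, Proposition \ref{two}. It says that forcing two distant parts of the interface to sit at different heights costs an energy bounded below uniformly in their distance and in the volume.

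\begin{remark}
We work at zero temperature, and do not address the conjecture of \cite{N} on the unperturbed 111 interface at positive temperature. The proof also leaves out $d\ge4$ and perturbations that violate (A2).
\end{remark}

\subsection{Applications}
Assumption (A2) is generic, and for the usual two--body interactions it reduces to one linear condition.

\begin{Pro}\label{appl}
{\rm(a)} Let $l\ge2$. Then {\rm(A2)} holds for Lebesgue almost every $\Phi$ in the vector space defined by {\rm(A1)}.

{\rm(b)} Let $\Phi$ be a translate of the finite sum
\[
J_0\big((S^3_0)^2-S^2\big)+\sum_{x\ne0}\big[J_x(S^1_0S^1_x+S^2_0S^2_x)+J'_x(S^3_0S^3_x-S^2)\big],
\]
and put $J=S^2\sum(J_x-J'_x)-S(S-\frac12)J_0$, the sum being over $x\neq0$ on level $0$. Then {\rm(A2)} holds if and only if $J\ne0$. One has $\mu_*=\frac12$ for $J>0$ and $\mu_*=0$ for $J<0$.
\end{Pro}

Thus Theorem \ref{main} covers a single--ion anisotropy of either sign when $S\ge1$. It also covers an Ising or an XY coupling of either sign between next--nearest neighbors, for every $S$.

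\subsection{Some ideas for the proof of Theorem \ref{main}}
Heuristically, a slowly varying height $\mu(y)$ has energy density $|\nabla\mu|^2+\e(V(\mu)-V_*)$. A step between two minima then has width $\xi=\e^{-1/2}$ and costs $1/\xi$ per unit length. The gap estimate of \cite{CM2} gives a rigorous lower bound of this form. The bound has an error proportional to the volume, so by itself it only shows that steps are rare.

To go further we remove a step by cutting it out and translating the two sides vertically. Two difficulties arise. First, the position of the step is a quantum variable. We find it by an adaptive sequence of weak measurements, starting at the largest scale, whose total cost is much less than the energy of the step. Second, the two sides have to be rejoined at a cost $o(1/\xi)$ per unit length, although the phase of $\zeta$ is not pinned. For this we measure $\zeta$ near the cut and insert a product state that follows the outcome.

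Localization estimates were used in quantum Peierls arguments by Fr\"ohlich and Lieb \cite{FL}. More recently Yin and Lucas \cite{YL} used them for gapless perturbations of classical models that order at positive temperature. No such classical model is available here. We also borrow the two--block estimate of \cite{GPV}, the Modica--Mortola bound \cite{Mod} and the projection method of \cite{HKL}.

The remaining sections contain the following.
\begin{enumerate}[(i)]
\item Section 2: the local lower bound on the energy.
\item Section 3: the energy of a step, which is the core of the paper.
\item Sections 4 and 5: the proofs of Theorem \ref{main} and Proposition \ref{appl}.
\end{enumerate}

\section{A local lower bound on the energy}

For a finite set $\Lambda\subset\Z^{d-1}$ of columns we work on $\ell^2(\Omega^\Lambda)$. Let $H_0(\Lambda)$ be the sum of $h$ over the bonds in $\Lambda\times\Z$, and
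\[
H(\Lambda)=H_0(\Lambda)+\e\sum_{y:\,y+Q_0\subset\Lambda}(W_y-V_*).
\]
A bond is \emph{active} unless its ends are both full or both empty. We write $D(\Lambda)$ for the number of active bonds in $\Lambda\times\Z$. A \emph{state} is a density matrix with $\av{D(\Lambda)}<\infty$, and operator inequalities are meant as quadratic forms. Let $E(\Lambda)$ be the infimum of $\av{H(\Lambda)}$. The product state with $\zeta=\zeta_*:=q^{-\mu_*}$ shows that $E(\Lambda)\le0$. Note that $H(\Lambda)$ is invariant under vertical translations.

Distances are in the sup norm, and $U^+$ is the $l$--neighborhood of $U$ in $\Lambda$. The symbol $\Av$ denotes a uniform average. Constants $c,C$ do not depend on $\e$, $\Lambda$ or the state, and $o(1)$ refers to $\e\to0$ with the same uniformity.

Put $\xi=\e^{-1/2}$ and $a=1/40$. Choose integers $r_0,r,R$, each dividing the next, with
\[
r_0\asymp\xi^{2/5},\qquad r\asymp\xi^{\frac2{d+1}+a},\qquad R\asymp\xi^{1+da}.
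\]
We partition $\Z^{d-1}$ into \emph{blocks} of side $R$, blocks into \emph{cells} of side $r$, and cells into \emph{small cubes} of side $r_0$. Set
\begin{equation}\label{scales}
m=r^{d-1},\qquad \gamma=R^{d-2}/\xi,\qquad\text{so that}\quad R^{d-1}r^{-(d+1)}\asymp\gamma\xi^{-a}.
\end{equation}
Thus $\gamma$ is the expected energy of a step that crosses a block.

For a set $U$ of columns let $u_U\in\ell^2(\Omega)$ be the empirical distribution of the column configurations in $U$. With $\|\cdot\|$ the $\ell^2$ norm, define
\[
\dd_k(U)=\|u_U-\theta_{\mu_*+k}\|,\qquad \dd(U)=\inf_{k\in\Z}\dd_k(U).
\]
The sum $\sum_\eta\theta_\mu(\eta)^{1/2}$ is bounded in $\mu$, and $(\theta-u)_+\le\theta^{1/2}|\theta-u|^{1/2}$. Hence every probability $u$ on $\Omega$ satisfies
\begin{equation}\label{tv}
\|u-\theta_\mu\|_{TV}\le C\|u-\theta_\mu\|^{1/2}.
\end{equation}
In particular the $\theta_{\mu_*+k}$ are uniformly separated in $\ell^2$. Define
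\[
g(t)=\inf_\mu\Big[V(\mu)-V_*+\big(t-\inf_k\|\theta_\mu-\theta_{\mu_*+k}\|\big)_+\Big].
\]
This function is nonnegative, nondecreasing and $1$--Lipschitz. By (A2) it is positive for $t>0$. For a union $A$ of cells let
\[
\cS(A)=\tfrac14H_0(A)+\e m\sum_{Q\subset A}g(\dd(Q))+c_0r^{d-3}\sum_{Q\sim Q'}\|u_Q-u_{Q'}\|^2 .
\]
The last sum is over adjacent cells of $A$, and $c_0>0$ is a small constant.

\begin{Pro}\label{lower}
For small $\e$ and every union of cells $A\subset\Lambda$,
\[
H(\Lambda)-H(\Lambda\setminus A)\ \ge\ \cS(A)-Cr^{-(d+1)}|A|-C_0\,\e H_0(A^+\setminus A).
\]
\end{Pro}

\subsection{Technical bounds}
We use two known results. By \cite{ASW}, on a finite connected graph whose bonds join consecutive levels, the kernel of $\sum h$ is spanned by the vectors $\bigotimes v(q^z\zeta)$. It is one--dimensional for each number of particles.

The second result is Theorem 1.1 of \cite{CM2}, in the form given by the unitary equivalence in Section 4 of that paper. For spin $\frac12$, the first nonzero eigenvalue of
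\begin{equation}\label{CM}
\sum_{i,j=1}^L\sum_{z=1}^{H-1}h_{(i,z),(j,z+1)}
\end{equation}
is at least $c(q)L$, for all $L$ and $H$.

Define
\[
K_{y,y'}=\sum_z\big(h_{(y,z),(y',z+1)}+h_{(y',z),(y,z+1)}+h_{(y,z),(y,z+1)}+h_{(y',z),(y',z+1)}\big),
\]
and let $D_{y,y'}$ count the active pairs in this sum. Let $P_U$ project onto the closed span of the vectors $\Psi(\zeta)^{\otimes U}$. Let $T^z_{y,y'}$ exchange the sites $(y,z)$ and $(y',z)$, and put $\sigma_y=(S^1,S^2,S^3)_{(y,0)}/S$.

\begin{Le}\label{tech}
\begin{enumerate}[\rm(i)]
\item $1-P_U\le C|U|\Av_{y,y'\in U}K_{y,y'}$.
\item For $y\neq y'$, $\ \sum_z(1-T^z_{y,y'})+(1-\sigma_y\cdot\sigma_{y'})\le CK_{y,y'}$.
\item For a path $y=y_0,\dots,y_k=y'$, $\ K_{y,y'}\le Ck\sum_iH_0(\{y_{i-1},y_i\})$. Hence, for a box $U$ with sides comparable to $s$, $\ \Av_{y,y'\in U}K_{y,y'}\le Cs^2H_0(U)/|U|$.
\item $D_{y,y'}\le C(1+K_{y,y'})$ and $cH_0(U)\le D(U)\le C(|U|+H_0(U))$. Moreover $|\av{\varphi,W_y\psi}|\le C\|D(y+Q_0)^{1/2}\varphi\|\,\|D(y+Q_0)^{1/2}\psi\|$.
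\item If $U,U'$ are disjoint and $|U|=|U'|=n$, then
\[
\|u_U-u_{U'}\|^2\le C/n+C\Av_{y\in U,\,y'\in U'}K_{y,y'}.
\]
\end{enumerate}
\end{Le}

\begin{proof}
(i) Represent each spin $S$ by the symmetric states of $2S$ spins $\frac12$, and apply \eqref{CM} with $L=2S|U|$. For a finitely supported vector we may then let the height tend to infinity.

(ii) Two sites on the same level that are joined to a common third site form a connected graph. The kernel for this graph is annihilated by $1-T^z$ and, when $z=0$, by $1-\sigma\cdot\sigma'$. We are then comparing two nonnegative matrices of fixed size, and we sum over $z$.

(iii) For adjacent columns the same argument gives $\sum_z(1-T^z_{y,y'})\le CH_0(\{y,y'\})$. In general $T^z_{y,y'}$ is a product of at most $2k$ adjacent exchanges, so $1-T^z_{y,y'}\le Ck\sum_i(1-T^z_{y_{i-1},y_i})$. Conjugation by $T^z_{y,y'}$ turns each of the first two terms of $K_{y,y'}$ into a vertical bond. This gives the first claim. The second follows by using paths that change one coordinate at a time.

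(iv) Since the isotropic Heisenberg bond is nonnegative,
\begin{equation}\label{ising}
h_{x,x'}\ge(1-\Delta^{-1})\big[S(\eta_x+\eta_{x'})-\eta_x\eta_{x'}\big]+S\sqrt{1-\Delta^{-2}}\,(\eta_{x'}-\eta_x).
\end{equation}
The bracket is at least $S$ on an active bond, and in $K_{y,y'}$ the last term telescopes to a constant. This bounds $D_{y,y'}$, and then $D(U)$ by (iii). The other two bounds hold because $h$ and $\Phi$ annihilate the configurations with no active bond in their support.

(v) Let $F=u_U-u_{U'}$ and $f=F(\eta_y)-F(\eta_{y'})$, where $\eta_y$ is the configuration of column $y$. Then $\|F\|^2=\Av_{y,y'}f$. If $T$ exchanges the columns $y$ and $y'$, then $|f+f\circ T|\le4/n$ and $|f|\le2\|F\|$. Therefore, for a unit vector $\psi$,
\[
\av f\le\frac2n+\frac12\sum f\,(|\psi|^2-|T\psi|^2)\le\frac Cn+C\av{\|F\|^2}^{1/2}\|(1-T)\psi\|.
\]
Finally $\|(1-T)\psi\|^2\le4\av{1-P_{\{y,y'\}}}\le C\av{K_{y,y'}}$ by (i).
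\end{proof}

\subsection{Proof of Proposition \ref{lower}}
Let $U$ be a small cube, $m_0=|U|$, $P=P_U$, and
\[
Y=\sum_{y+Q_0\subset U}(W_y-V_*)-m_0\,g(\dd(U)).
\]
The operator $Y$ conserves the number of particles $N$ in $U$, counted relative to a fixed configuration. Given $n$, choose $\mu$ so that $N$ has mean $n$ under $\nu=\theta_\mu^{\otimes U}$. Then the vector in the range of $P$ with $N=n$ is $\sqrt{\nu_n}$, where $\nu_n=\nu(\cdot\,|\,N=n)$. Under $\nu$, $N$ is a sum of independent Bernoulli variables, up to a shift, with variance of order $m_0$. The local limit theorem gives $\nu(N=n)\ge cm_0^{-1/2}$.

The expectation of $W_y$ in $\sqrt{\nu_n}$ is $\nu_n(w_y)$, where $w_y=\mathrm{Re}\,(W_y\sqrt\nu)/\sqrt\nu$. This function depends on the columns in $y+Q_0$ and is bounded by $CD(y+Q_0)$. Under $\nu$ it has mean $V(\mu)$ and bounded variance. Thus $\Av_yw_y-V(\mu)$ and $\|u_U-\theta_\mu\|$ have second moments $O(m_0^{-1})$ under $\nu$, and $O(m_0^{-1/2})$ under $\nu_n$. The definition of $g$ now yields
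\[
PYP\ge-Cm_0r_0^{-1/4}.
\]
Put $D'=D(U)+m_0$. By Lemma \ref{tech}(i), (iii) and (iv),
\[
PD'P\le Cm_0,\qquad (1-P)D'(1-P)\le Cm_0r_0^2H_0(U).
\]
We bound the other three blocks of $Y$ by Lemma \ref{tech}(iv) and Schwarz' inequality, and obtain
\[
\e Y\ge-C\e m_0r_0^{-1/4}-C\e m_0r_0^{9/4}H_0(U)\ge-Cr^{-(d+1)}m_0-o(1)H_0(U).
\]

Next let $Q$ be a cell, and average over its small cubes $U$. For $t>0$, Lemma \ref{tech}(iii) and (v) give
\[
g(\dd(Q))-\Av_Ug(\dd(U))\le t+\frac1t\Av_U\|u_U-u_Q\|^2\le t+\frac C{tm_0}+\frac{Cr^2}{tm}H_0(Q).
\]
With $t=\xi^{-1/10}$, the right side multiplied by $\e m$ is at most $Cr^{-(d+1)}m+o(1)H_0(Q)$. The same parts of the lemma give
\[
r^{d-3}\|u_Q-u_{Q'}\|^2\le Cr^{-(d+1)}m+CH_0(Q\cup Q')
\]
for adjacent cells.

Finally, at most $C|A|/r_0$ terms $W_y$ meet $A$ without lying in a small cube. For each of them $W_y-V_*\ge-C(1+H_0(y+Q_0))$. The bonds that appear here either meet $A$ or lie in $A^+\setminus A$. Summing all these bounds, with $c_0$ small, proves the proposition. \qed

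\subsection{Weak measurements}
Let $\chi_j$ be real functions of the configuration with $\sum_j\chi_j^2=1$. To \emph{measure} $(\chi_j)$ in a state $\rho$ means to pass, with probability $\av{\chi_j^2}$, to the state $\chi_j\rho\chi_j/\av{\chi_j^2}$. On average, this preserves the expectation of every function of the configuration. The \emph{cost} of the measurement is the average increase of the energy.

Suppose that the $\chi_j$ depend only on the columns in $U$. Suppose also that $\sum_j(\chi_j(\eta)-\chi_j(\eta'))^2\le\tau$ whenever $\eta$ and $\eta'$ agree outside the support of a single term of $H(\Lambda)$. Then
\begin{equation}\label{ims}
\sum_j\chi_jH(\Lambda)\chi_j-H(\Lambda)\le C\tau D(U^+).
\end{equation}
This is the IMS formula \cite{CFKS}. Indeed, the operation adds to each matrix element $t(\eta,\eta')$ of a term $t$ the quantity $-\frac12t(\eta,\eta')\sum_j(\chi_j(\eta)-\chi_j(\eta'))^2$, and one applies Schur's test. The same argument gives \eqref{ims} for $K_{y,y'}$, with $D_{y,y'}$ on the right. If the $\chi_j$ depend only on the sites of $U\times\{0\}$, the right side can be replaced by $C\tau|U|$.

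From now on $\delta>0$ is a fixed small number. It is subject to finitely many smallness conditions that do not involve $\e$, and constants may depend on it. The \emph{label} of $U$ with tolerance $\delta$ is measured as follows. Let $\phi$ be smooth, equal to $0$ on $[0,1]$ and to $\pi/2$ on $[2,\infty)$. Put $\chi_k=\cos\phi(\dd_k(U)/\delta)$ for $k\in\Z$, and $\chi_*=\sin\phi(\dd(U)/\delta)$. After the outcome $k$ the state is supported on $\{\dd_k(U)\le2\delta\}$. After the outcome $*$ it is supported on $\{\dd(U)\ge\delta\}$. In \eqref{ims} we may take $\tau=C|U|^{-2}$.

\begin{Le}\label{row}
Let $\Gamma$ be a row of at least $R/r$ consecutive cells. Consider the configurations in which $\Gamma$ contains a cell with $\dd(Q)\ge\delta$, or two adjacent cells with $\|u_Q-u_{Q'}\|\ge\delta$. Any state supported on them has $\av{\cS(\Gamma)}\ge c\,r^{d-2}/\xi$.
\end{Le}

\begin{proof}
We bound the last two terms of $\cS(\Gamma)$ pointwise. In the second case they are at least $c_0\delta^2r^{d-3}$, and $r\le\xi$. In the first case take $\lceil\xi/r\rceil$ consecutive cells that include $Q$. If all of them have $\dd\ge\delta/2$, they contribute $\e m(\xi/r)g(\delta/2)$. Otherwise Schwarz' inequality shows that the last term is at least $c\,r^{d-3}\cdot r/\xi$.
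\end{proof}

\section{The energy of a step}

Let $\Lambda$ be a box made of blocks. Two blocks \emph{touch} if they share a side or a corner. We write $3B$ for the union of $B$ and the blocks of $\Lambda$ that touch it. We say that $B$ is \emph{flat} in a configuration if there is $k$ such that $\dd_k(B')\le4\delta$ for every block $B'\subset3B$.

\begin{Th}\label{step}
Let $\e$ be small and let $B_0$ be a block of $\Lambda$. Every state supported on configurations in which $B_0$ is not flat satisfies
\[
\av{H(\Lambda)}\ge E(\Lambda)+c\gamma .
\]
\end{Th}

We first explain how to match a product state to a state of low energy. Then we treat the two dimensions separately.

\subsection{Measuring the parameter $\zeta$}
All the parameters $\zeta$ in this section lie in the compact annulus of heights $|\mu-\mu_*|\le1$. Let $p_{y,z}(\zeta)$ project the site $(y,z)$ onto $v(q^z\zeta)$, and put $N_y(\zeta)=\sum_z(1-p_{y,z}(\zeta))$. We have $\|p_{y,z}(\zeta)-p_{y,z}(\zeta')\|\le Cq^{|z|}|\zeta-\zeta'|$, and $h$ annihilates the flat interfaces. Hence
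\begin{equation}\label{N}
N_y(\zeta')\le2N_y(\zeta)+C|\zeta-\zeta'|^2,\qquad
H_0(\{y,y'\})\le C\big(N_y(\zeta)+N_{y'}(\zeta)\big).
\end{equation}

Consider a product state $\bigotimes_{y\in A}\Psi(\zeta(y))$ with heights $\mu(y)$. In it, $\av{W_y}$ differs from $V(\mu(y))$ by at most $C\sum_{y'\in y+Q_0}|\zeta(y')-\zeta(y)|$. Using also $\e t\le\e^2+t^2$, we get
\begin{equation}\label{prod}
\av{H(A)}\le C\sum_{y\sim y'}|\zeta(y)-\zeta(y')|^2+C\e\sum_y(\mu(y)-\mu_*)^2+C\e^2\#\{y:\zeta(y)\ne\zeta_*\}.
\end{equation}

Let $Z(U)=\Av_{y\in U}\sigma^3_y$, and let $Z_k$ be the mean of $\sigma^3$ under $\theta_{\mu_*+k}$. The sequence $Z_k$ is increasing, and \eqref{tv} gives
\begin{equation}\label{Z}
|Z(U)-Z_k|\le C\dd_k(U)^{1/2}.
\end{equation}
Fix a short closed interval $I$ centered at $Z_0$, and let $\mathcal B$ be the band of unit vectors $n\in\R^3$ with $n^3\in I$. Let $n(\zeta)$ be the mean of $\sigma$ in $v(\zeta)$. Fix a Lipschitz function $f:\R\to[-1,1]$ that vanishes at every $Z_k$ and satisfies $n^3(q^{-\mu_*-f(t)})=t$ for $t\in I$. For $X\in\R^3$ put
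\[
X^\perp=X^1-iX^2,\qquad \mathsf t(X)=X^\perp/\max(|X^\perp|,c_1),\qquad 2c_1=\min_{\mathcal B}|n^\perp|.
\]
We call $\zeta$ \emph{compatible} with $X$ if its height is $\mu_*+f(X^3)$ and if $\zeta/|\zeta|=\mathsf t(X)$ whenever $|\mathsf t(X)|=1$. For $X$ in a bounded set, a compatible $\zeta$ satisfies $|n(\zeta)-X|\le C\dist(X,\mathcal B)$.

Let $Q$ be a cell. On each site $(u,0)$, $u\in Q$, perform the coherent state measurement $\frac{2S+1}{4\pi}|n\rangle\langle n|\,dn$ on the unit sphere, and then discard the site. With $n_u$ the outcome, the variable $\frac{S+1}{S}n_u$ is an unbiased estimator of $\sigma_u$. Put $X_Q=\frac{S+1}S\Av_un_u$. We write $\E$ for the average over outcomes.

\begin{Le}\label{tomo}
For any state and any distinct cells $Q,Q'$,
\begin{gather}
\E|X_Q-X_{Q'}|^2\le\frac Cm+C\Av_{u\in Q,\,u'\in Q'}\av{K_{u,u'}},\label{t1}\\
\E f(X^3_Q)^2\le C/m+C\av{\dd(Q)}.\label{t2}
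\end{gather}
Suppose that the state is supported on $\{\dd_0(Q)\le2\delta\}$, that $y\notin Q$, and that $\zeta$ is a function of $X_Q$ compatible with it. Then
\begin{equation}\label{t3}
\E\av{N_y(\zeta)}\le C\log\xi\,\Big(\frac1m+\Av_{u\in Q}\av{K_{y,u}}\Big).
\end{equation}
\end{Le}

\begin{proof}
Since $\sigma_u\cdot\sigma_{u'}\le1$ for $u\neq u'$, we have $\E|X_Q|^2\le1+C/m$. Together with Lemma \ref{tech}(ii) this gives \eqref{t1}. The measurement of $n_u^3$ is diagonal in the configuration basis. So $X^3_Q$ is distributed as $Z(Q)$ plus a noise that, given the configuration, is centered with variance $O(1/m)$. Now \eqref{t2} follows from \eqref{Z}.

To prove \eqref{t3}, write $X=X_Q$ and $p=1/m+\Av_u\av{K_{y,u}}$.

\emph{Level zero.} By Lemma \ref{tech}(ii), the operator
\[
1-2\sigma_y\cdot X+|X|^2=(1-|X|)^2+2|X|\big(1-\sigma_y\cdot X/|X|\big)
\]
has mean at most $Cp$. It dominates a constant times the sum of $(1-|X|)^2$ and the projection orthogonal to the coherent state in the direction of $X$. By \eqref{Z} and Chebyshev's inequality, $|X^3-Z_0|\le|I|/4$ except with probability $C/m$. Thus $\E\dist(X,\mathcal B)^2\le Cp$, and therefore $\E\av{1-p_{y,0}(\zeta)}\le Cp$.

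\emph{Nearby levels.} We claim that, on one column,
\begin{equation}\label{pin}
1-|\Psi(\zeta)\rangle\langle\Psi(\zeta)|\le C\big(K_{y,y}+1-p_{y,0}(\zeta)\big).
\end{equation}
This is a gap estimate for the chain in a pinning field, in the spirit of \cite{CNS}. Let $P=P_{\{y\}}$. By Lemma \ref{tech}(i) it is enough to show that $1$ is a simple isolated eigenvalue of $Pp_{y,0}(\zeta)P$. Uniformity in $\zeta$ then follows by compactness.

In the basis indexed by the number of particles this operator is a band matrix. At either end its off--diagonal entries tend to zero, and its diagonal entries tend to a limit smaller than $1$. So its essential spectrum lies below $1$. Next, a vector in $\ker h_{x,x'}$ that equals the prescribed coherent state at one site equals the prescribed one at the other site as well. Indeed, up to invertible one--site maps, that kernel consists of the symmetric tensors. Hence $\Psi(\zeta)$ is the only eigenvector with eigenvalue $1$.

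By \eqref{pin}, $\E\av{1-p_{y,z}(\zeta)}\le Cp$ for every $z$. Choose $M=O(\log\xi)$ with $q^{2M}\le1/m$. The levels $|z|\le M$ contribute at most $CMp$ to \eqref{t3}. Also $\av{\eta_{(y,M)}}\le Cp$, and then $\Av_u\av{\eta_{(u,M)}}\le Cp$ by Lemma \ref{tech}(ii).

\emph{Distant levels.} On the support of the state, \eqref{tv} gives $\Av_u\eta_{(u,z)}\le S/2$ for all $z\ge M$. Sum \eqref{ising} over the pairs $(y,z),(u,z+1)$ and $(u,z),(y,z+1)$ with $z\ge M$, and average over $u$. We get
\[
\Av_u\av{K_{y,u}}\ge(1-\Delta^{-1})\frac S2\sum_{z\ge M}\av{\eta_{(y,z)}}-S\Big\langle\eta_{(y,M)}+\Av_u\eta_{(u,M)}\Big\rangle .
\]
Since $1-p_{y,z}(\zeta)\le C\eta_{(y,z)}+Cq^{2z}$, the levels above $M$ contribute at most $Cp$. The levels below $-M$ are treated in the same way, with holes in place of particles.
\end{proof}

\subsection{The case $d=2$}
Here $m=r$ and $\gamma=1/\xi$. For $n$ a multiple of $r$ put
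\[
\widehat H_n=H([1,n])-C_0\,\e H_0([n-l+1,n]),
\]
and let $e_n$ be the infimum of $\av{\widehat H_n}$. Let $\bar e_n$ be the infimum of $\av{H([1,n])}$ over the states whose last $l$ columns are in the state $\Psi(\zeta_*)$. For $n=0$ all these quantities are zero. Clearly $e_n\le\bar e_n$. Appending columns in the state $\Psi(\zeta_*)$ shows that $\bar e_{n+R}\le\bar e_n$. By Proposition \ref{lower} and \eqref{scales}, for $0<n-n'\le R$,
\begin{equation}\label{rec}
\widehat H_n\ge\widehat H_{n'}+\tfrac12\cS\big((n',n]\big)-\err,\qquad \err:=CRr^{-3}=o(\gamma).
\end{equation}

\begin{Le}\label{glue}
$\bar e_n\le e_n+o(\gamma)$, uniformly over the multiples $n$ of $R$.
\end{Le}

\begin{proof}
We prove $\bar e_n\le e_n+\kappa$ by induction on $n$, with $\kappa=o(\gamma)$ chosen at the end. Take a state with $\av{\widehat H_n}\le e_n+\err$, and let $B$ be the last block. If $\av{\cS(B)}\ge4\,\err$, then \eqref{rec} gives $e_n\ge e_{n-R}$, and so $\bar e_n\le\bar e_{n-R}\le e_n+\kappa$.

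Otherwise the first half of $B$ contains three consecutive cells $Q'',Q',Q$, from left to right, with
\begin{equation}\label{three}
\av{\cS(Q''\cup Q'\cup Q)}\le Cr^{-2}.
\end{equation}
In particular $\av{g(\dd(Q))}\le C\xi^{-3a}$, so that $\av{\dd(Q)}=o(1)$. Moreover $\av{K_{y,u}}\le C/r$ for $y\in Q'$ and $u\in Q$. Let $n''$ and $n'$ be the right ends of $Q''$ and $Q'$, and let $Y=\widehat H_{n''}-e_{n-R}+\err$. By \eqref{rec}, $Y\ge0$ and
\begin{equation}\label{Y}
\av Y\le e_n-e_{n-R}+3\,\err\le\kappa+3\,\err .
\end{equation}
For the last inequality we used $e_n\le\bar e_n\le\bar e_{n-R}$. We now modify the state in three steps.

(1) Measure the label of $Q$. Reject the outcome $*$, which has probability $o(1)$. After the outcome $k$, translate the state down by $k$. By \eqref{ims} for $K_{y,u}$, the bound $\av{K_{y,u}}\le C/r$ persists on average. Next measure $X_Q$, choose a compatible $\zeta$, and discard all the columns to the right of $n'$. By Lemma \ref{tomo},
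\[
\E f(X_Q^3)^2=o(1),\qquad \E\av{N_y(\zeta)}\le p:=Cr^{-1}\log\xi\quad(y\in Q').
\]

(2) Let $w=\lceil\xi^{1/2}\rceil$, so that $w=o(r)$ and $wp=o(1)$. Let $\Pi_j$ project each of the columns $j,\dots,n'$ onto $\Psi(\zeta)$. Apply the contraction
\[
\Pi=\frac1w\sum_{n'-w<j\le n'}\Pi_j
\]
to the state, without normalizing. Since $\Pi^2\ge\Pi_{n'-w+1}$, the trace decreases by at most $wp$ on average. Column $n'$ is now exactly in the state $\Psi(\zeta)$.

Let $h=H_0(\{y,y+1\})$ with $n''\le y<n'$. For $j\le y$ we have $h\Pi_j=0$. For $j\ge y+2$ the operators $h$ and $\Pi_j$ commute. For $j=y+1$, \eqref{N} gives $\Pi_jh\Pi_j\le CN_y(\zeta)$. Therefore
\[
\Pi h\Pi\le2h+Cw^{-2}N_y(\zeta),
\]
where the last term is present for only $w$ values of $y$. By \eqref{three}, the total energy of these bonds is now at most $Cr^{-2}+Cp/w=o(\gamma)$.

(3) Append the columns $n'+1,\dots,n$ in a product state. Its height moves linearly from that of $\zeta$ to $\mu_*$ over $\lceil\xi\rceil$ columns. Its phase moves linearly to zero over $\lceil R/4\rceil$ columns. By \eqref{prod}, the mean energy of $[n',n]$ is at most
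\[
C\xi^{-1}\E f(X_Q^3)^2+C/R+C\e^2R=o(\gamma).
\]

The sum over the accepted outcomes has trace at least $3/4$. After normalization it is an admissible state for $\bar e_n$. There are $O(r)$ terms $W_y$ that lie neither in $[1,n'']$ nor in $[n',n]$. By Lemma \ref{tech}(iv) they contribute $O(\e r)+o(\gamma)=o(\gamma)$. So $\av{H([1,n])-\widehat H_{n''}}\le\kappa_0$ in the new state, where $\kappa_0=o(\gamma)$ does not depend on $\kappa$.

All our operations commute with $Y\ge0$. Hence the new expectation of $Y$ is at most $\frac43$ times the old one. By \eqref{Y},
\[
\bar e_n\le e_{n-R}-\err+\tfrac43\av Y+\kappa_0\le e_n+\tfrac13\kappa+3\,\err+\kappa_0 .
\]
The choice $\kappa=\frac32(3\,\err+\kappa_0)$ closes the induction.
\end{proof}

We can now prove Theorem \ref{step} for $d=2$. The set $\Lambda\setminus3B_0$ consists of two intervals, possibly empty, of lengths $n_1$ and $n_2$. Define $e'_n$ and $\bar e'_n$ as above, using the left end instead of the right end. Lemma \ref{glue} holds for them with the same proof.

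Since $B_0$ is not flat, Lemma \ref{row} applies to the row $3B_0$. Proposition \ref{lower} then gives
\[
\av{H(\Lambda)}\ge e_{n_1}+e'_{n_2}+c\gamma-o(\gamma).
\]
On the other hand, filling $3B_0$ with columns in the state $\Psi(\zeta_*)$ shows that $E(\Lambda)\le\bar e_{n_1}+\bar e'_{n_2}$. Lemma \ref{glue} concludes the proof. \qed

\subsection{The case $d=3$}
Now $m=r^2$ and $\gamma=R/\xi$. Let $w\asymp\xi^{1+a}$ be a multiple of $r$. We shall use the relations
\begin{equation}\label{exps}
\frac{r^2}R\asymp\frac{R^2}{\gamma m^2}\asymp\frac R{\gamma w}\asymp\xi^{-a},\qquad
\frac wR\asymp\frac R{\gamma m}\asymp\xi^{-2a}.
\end{equation}

A \emph{corridor} of a block $B$ is a row of cells that crosses $3B$ parallel to either axis. Once the labels of its cells have been measured, a corridor is \emph{clean} if all the outcomes are equal to the same integer. The block is \emph{good} if at most $\delta R/r$ of its corridors are not clean, and \emph{bad} otherwise.

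Perpendicular corridors intersect. So all the clean corridors of a good block carry the same integer, which we call the label of the block. Good blocks that touch have the same label, because they have clean corridors with a cell in common. A good block is flat on the whole support of the state. For a bad block, Lemma \ref{row} gives
\begin{equation}\label{bad}
\av{\cS(3B)}\ge c\gamma .
\end{equation}

\smallskip\noindent\emph{Step 1: locating a contour.}
We grow a set $\cC$ of blocks, connected under touching, starting from $\cC=\{B_0\}$. Let $\partial\cC$ be the set of blocks outside $\cC$ that touch it. Put $\Theta=\xi^{a/2}R^2$. We repeat the following two operations until neither changes anything.
\begin{enumerate}[(a)]
\item Suppose a block $B\notin\cC$ lies within two blocks of $\cC$ and has $\av{D(B^+)}>\Theta$ in the current state. Then call $B$ \emph{heavy} and add $3B$ to $\cC$.
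\item For each $B\in\cC\cup\partial\cC$, measure the labels of the cells of $3B$ that have not yet been measured. Add the bad blocks of $\partial\cC$ to $\cC$.
\end{enumerate}
The procedure stops because $\Lambda$ is finite. From now on $\av\cdot$ refers to the final state, which depends on the outcomes. The block $B_0$ is bad, and all the blocks of $\partial\cC$ are good. Every block outside $\cC$ and within two blocks of it has $\av{D(B^+)}\le\Theta$.

\smallskip\noindent\emph{Step 2: choosing the cut.}
For $B\in\partial\cC$ let $B_t\subset\Lambda$ be the $t$--neighborhood of $B$, and put
\[
G_B(t)=\gamma+\av{\cS(B_t\setminus\cC)},\qquad t\in r\Z\cap[0,R].
\]
This function is nondecreasing and lies between $\gamma$ and $C\Theta$. So its logarithm increases by at most $C\log\xi$ in total. By Markov's inequality, three quarters of the values $t\in[R/3,2R/3]$ satisfy
\begin{equation}\label{ann}
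\big\langle\cS\big((B_{t+s}\setminus B_{t-s})\setminus\cC\big)\big\rangle\le C\,\frac sR\,\log\xi\;G_B(t)
\qquad\text{for }s=3r\text{ and }s=3w .
\end{equation}
Since $B$ is good, we can choose such a value $t(B)$ for which the corridors running along the inner sides of the square $B_{t(B)}$ are clean. Sides that lie beyond the boundary of $\Lambda$ are ignored. Put
\[
A=\cC\cup\bigcup_{B\in\partial\cC}B_{t(B)},\qquad \mathcal G=\gamma|\cC|+\av{\cS(A)},
\]
where $|\cC|$ is the number of blocks in $\cC$. Then $\sum_{B\in\partial\cC}G_B(t(B))\le C\mathcal G$. The set $\Lambda\setminus A$ is at distance at least $R/3$ from $\cC\cup\partial\cC$.

We now estimate the cost of Step 1. Recall that the measurements preserve, on average, the expectations of functions of the configuration. By \eqref{ims}, Lemma \ref{tech}(iv) and \eqref{exps}, the total cost is at most
\begin{equation}\label{cost}
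Cm^{-2}\,\E\big[\Theta|\cC|+\av{H_0(A)}\big]=o(1)\,\E\mathcal G .
\end{equation}
For the same reason,
\[
\Theta\,\E\#\{\text{heavy blocks}\}\le\E\sum_{B\in\cC}\av{D(B^+)}\le C\,\E\big[R^2|\cC|+\av{H_0(A)}\big].
\]
Thus $\gamma\,\E\#\{\text{heavy blocks}\}=o(1)\,\E\mathcal G$. Every block of $\cC$ is bad or belongs to $3B$ for a heavy $B$. So \eqref{bad} implies
\begin{equation}\label{gain}
\gamma\le\E\mathcal G\le C\,\E\av{\cS(A)} .
\end{equation}

\smallskip\noindent\emph{Step 3: aligning the heights.}
Define an antisymmetric function $\alpha$ on pairs of touching blocks. If $B\in\cC$ and $B'\notin\cC$, let $\alpha(B,B')$ be the label of $B'$. If both blocks or neither belong to $\cC$, let $\alpha(B,B')=0$. The sum of $\alpha$ around any triangle is zero, and triangles generate all the cycles. So $\alpha$ is the gradient of an integer function $k$, which we take to be zero on the connected set $\cC$. Then $k$ equals the label on $\partial\cC$, and it takes the same value on touching blocks outside $\cC$.

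Discard the columns in $\cC$, and translate each remaining block $B$ down by $k(B)$. This changes no term of $H(\Lambda)$ or of $\cS$ that is supported outside $\cC$. Call a cell of $A$ a \emph{wall cell} if it shares a side with a cell of $\Lambda\setminus A$. Each wall cell lies in one of the clean corridors chosen in Step 2. It therefore now satisfies $\dd_0(Q)\le2\delta$.

\smallskip\noindent\emph{Step 4: filling the hole.}
Measure $X_Q$ in the cells of $A$ within distance $2w$ of $\Lambda\setminus A$, and then discard all of $A$. We write $\E'$ for the average over the randomness in this step.

Interpolate the values $X_Q$ to a field $X(y)$, using weights proportional to $(1-\dist(y,Q)/r)_+$. Let $o_Q$ be the maximum of $|X_Q-X_{Q'}|$ over the measured cells $Q'$ that touch $Q$. For $y\in Q$ we have $|X(y)-X_Q|\le o_Q$ and $|\nabla X(y)|\le Co_Q/r$. Let $3Q$ be the union of $Q$ and the cells that touch it. By \eqref{t1} and Lemma \ref{tech}(iii),
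\begin{equation}\label{osc}
\E'o_Q^2\le C/m+C\av{H_0(3Q)}.
\end{equation}

For $y\in A$ put $\varphi_s(y)=\big(1-(\dist(y,\Lambda\setminus A)-1)/s\big)_+$, and define
\[
\mu(y)=\mu_*+\varphi_\xi(y)f(X^3(y)),\qquad
\mathsf t_y=\varphi_w(y)\,\mathsf t(X(y))+1-\varphi_w(y).
\]
The field $\mathsf t_y$ takes values in the closed unit disc. It cannot simply be normalized, because the phase may wind around $A$. Following \cite{HKL}, pick $b$ uniformly in the disc of radius $\frac12$. Let $\pi_b(t)$ be the point where the ray from $b$ through $t$ meets the unit circle. Then $\pi_b$ fixes the circle, and $|\pi_b(t)-\pi_b(t')|\le C\min(1,|t-t'|/|t-b|)$. Integrating over $b$ gives
\begin{equation}\label{ray}
\Av_b|\pi_b(t)-\pi_b(t')|^2\le C\log\xi\;|t-t'|^2+C\xi^{-10}.
\end{equation}
We fill $A$ with the product state given by $\zeta(y)=q^{-\mu(y)}\pi_b(\mathsf t_y)$. Beyond distance $w+1$ from $\Lambda\setminus A$, this field equals $\zeta_*$.

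We claim that in the new state the mean of $H(\Lambda)-H(\Lambda\setminus A)$ is at most $o(1)\mathcal G$. Every contribution arises near the boundary of some square $B_{t(B)}$ and outside $\cC$. It is therefore enough to bound the contribution of one square by $o(G)$, where $G=G_B(t(B))$. Let $\cS_r$ and $\cS_w$ be the left sides of \eqref{ann} for $s=3r$ and $s=3w$. By \eqref{exps},
\begin{equation}\label{SS}
r\cS_r\le C\xi^{-a}\log\xi\;G,\qquad \cS_w\le C\xi^{-2a}\log\xi\;G .
\end{equation}

\emph{The interior of $A$.} We use \eqref{prod}. By \eqref{osc} and \eqref{ray}, the gradients of $X$ and of $\varphi_w$ contribute at most
\[
C\log\xi\,\Big(\frac{Rw}{m^2}+\cS_w+\frac Rw\Big)+o(\gamma)=o(G).
\]
The last term of \eqref{prod} is $O(\e^2Rw)=o(\gamma)$.

What remains comes from the gradient of $\varphi_\xi$ and from the term $\e(\mu-\mu_*)^2$. Up to terms already counted, it is at most $C\e m\sum_Q\E'f(X_Q^3)^2$. This sum runs over the $O(R\xi/m)$ cells within distance $\xi+1$ of the cut. For every $\delta_1>0$ we have $\dd\le\delta_1+C(\delta_1)g(\dd)$. So \eqref{t2} bounds this contribution by
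\[
C(\delta_1+1/m)\gamma+C(\delta_1)\cS_w .
\]
As $\delta_1$ is arbitrary, this is $o(G)$.

\emph{The bonds across the cut.} Let $Q$ be a wall cell, and let $y\notin A$ be adjacent to $y'\in Q$. The parameter $\zeta_Q=q^{-\mu_*-f(X_Q^3)}\pi_b(\mathsf t(X_Q))$ is compatible with $X_Q$. By \eqref{N}, the bonds between $y$ and $y'$ have energy at most
\[
C\av{N_y(\zeta_Q)}+C|\zeta(y')-\zeta_Q|^2 .
\]
Join $y$ to $u\in Q$ by a path that runs first perpendicular and then parallel to the cut. Lemma \ref{tech}(iii) shows that the average of $K_{y,u}$, over $u\in Q$ and over the $r$ columns $y$ along a side of $Q$, is at most $CH_0(3Q)$. By \eqref{t3}, \eqref{osc} and \eqref{ray}, all these bonds together contribute at most
\[
C\log\xi\,\big(R/m+r\cS_r\big)+o(\gamma)=o(G).
\]

\emph{The terms $W_y$ across the cut.} There are $O(R)$ of them. By Lemma \ref{tech}(iv) they contribute at most $C\e(R+\cS_r+G)=o(G)$. This proves the claim.

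\smallskip\noindent\emph{Step 5: conclusion.}
Steps 3 and 4 do not change the mean of $H(\Lambda\setminus A)$, and the new state has energy at least $E(\Lambda)$. Apply Proposition \ref{lower} to the state at the end of Step 1. Its two error terms are $o(1)\mathcal G$, by \eqref{scales} and \eqref{SS}. That state therefore satisfies
\[
\av{H(\Lambda)}\ge E(\Lambda)+\av{\cS(A)}-o(1)\mathcal G .
\]
Average over the outcomes of Step 1, subtract the cost \eqref{cost}, and use \eqref{gain}. The original state has energy at least $E(\Lambda)+c\gamma$. \qed

\section{Proof of Theorem \ref{main}}

Let $\Lambda$ be a cube of side $2^JR$. Its dyadic subcubes of side $2^jR$ are said to be of \emph{generation} $j$. Note that $R^{1-d}=o(\gamma)$ for both values of $d$. The next proposition shows that a difference of heights at any distance can be turned into a step at a known place, at a negligible cost.

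\begin{Pro}\label{two}
Let $\e$ be small, let $B_0,B_1$ be blocks of $\Lambda$, and let $k_0\ne k_1$. Every state supported on $\{\dd_{k_0}(B_0)\le10\delta,\ \dd_{k_1}(B_1)\le10\delta\}$ satisfies $\av{H(\Lambda)}\ge E(\Lambda)+c\gamma$.
\end{Pro}

\begin{proof}
We may assume $0=k_0<k_1$. Put $\bar Z=(Z_0+Z_1)/2$ and $\beta=(Z_1-Z_0)/8$, so that $|\bar Z-Z_k|\ge4\beta$ for all $k$. By \eqref{Z}, for small $\delta$ the condition $\dd_k(U)\le10\delta$ implies $|Z(U)-Z_k|\le\beta$. Let $\beta_j=c\,2^{-j/4}$, with $c$ chosen so that $3\sum_j\beta_j\le\beta$.

Fix a smooth function $\chi$ supported in $[-1,1]$ with $\sum_{i\in\Z}\chi(\cdot-i)^2=1$. To \emph{read} a cube $U$ of generation $j$ means to measure the functions $\chi(Z(U)/\beta_j-i)$. The reading $i\beta_j$ is within $\beta_j$ of $Z(U)$ on the support of the resulting state. Only level zero is involved, so the cost is at most
\[
C\beta_j^{-2}|U|^{-1}\le CR^{1-d}2^{-j/2},
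\]
whatever the state. We shall read a bounded number of cubes of each generation. The total cost is then $O(R^{1-d})=o(\gamma)$.

Call a connected family of at most $2^d$ cubes of the same generation \emph{$b$--crossing} if, on the support of the state,
\[
\min_UZ(U)\le\bar Z+b,\qquad \max_UZ(U)\ge\bar Z-b .
\]

First read the chain of cubes that goes from $B_0$ up through its ancestors to $\Lambda$, and then down to $B_1$. The first reading is below $\bar Z$ and the last is above. So some parent and child in the chain have readings on opposite sides of $\bar Z$, with equality allowed. The value of $Z$ on the parent is the average over its children. Hence these children, of generation $j$ say, form a $\beta_j$--crossing family.

Given a $b$--crossing family of generation $j$, read all its members. By connectedness there are equal or adjacent members $U,U'$ whose readings are at most $\bar Z+b+\beta_j$ and at least $\bar Z-b-\beta_j$ respectively. Thus $\{U,U'\}$ is $(b+2\beta_j)$--crossing. If $j>0$, so is the family of their children, and we repeat the operation.

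We end with equal or adjacent blocks $U,U'$, determined by the outcomes, such that $Z(U)\le\bar Z+\beta$ and $Z(U')\ge\bar Z-\beta$. If $U$ were flat, some $Z_k$ would lie within $2\beta$ of $\bar Z$, which is impossible. So Theorem \ref{step} applies after every sequence of outcomes.
\end{proof}

Now fix $\e$ and let $J$ be large. Proposition \ref{lower} with $A=\Lambda$, together with Lemma \ref{tech}(iv), shows that
\begin{equation}\label{apriori}
\av{D(\Lambda)}\le C|\Lambda|\qquad\text{whenever }\av{H(\Lambda)}\le E(\Lambda)+1 .
\end{equation}

\emph{Fixing the height.} Take a state of energy at most $E(\Lambda)+R^{1-d}$. By \eqref{apriori} there is a block $B_0$ with $\av{D(B_0^+)}\le CR^{d-1}$. Measure the label of $B_0$ with tolerance $5\delta$, which costs $O(R^{1-d})$. After the outcome $*$ the block is not flat. By Theorem \ref{step} this outcome has probability $o(1)$. So some integer outcome leaves a state of energy at most $E(\Lambda)+CR^{1-d}$.

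Let $E'$ be the infimum of the energy over the states supported on $\{\dd_0(B_0)\le10\delta\}$. A vertical translation shows that $E'\le E(\Lambda)+CR^{1-d}$. Let $\psi_J$ be a finitely supported unit vector, supported on the same set, with energy at most $E'+1/J$.

In the state $\psi_J$, measure the label of a uniformly chosen block with tolerance $5\delta$. By \eqref{apriori} the mean cost is $O(R^{1-d})$. By Theorem \ref{step} and Proposition \ref{two}, every outcome other than $0$ leaves a state of energy at least $E(\Lambda)+c\gamma$. These outcomes therefore have total probability $O(R^{1-d}/\gamma)=o(1)$. Let $\bar\theta_J$ be the law of a uniformly chosen column in $\psi_J$. Then $\|\bar\theta_J-\theta_{\mu_*}\|\le11\delta$ for small $\e$, and by \eqref{tv}
\begin{equation}\label{law}
\|\bar\theta_J-\theta_{\mu_*}\|_{TV}\le C_1\delta^{1/2},
\end{equation}
where $C_1$ does not depend on $\delta$.

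\emph{The infinite volume limit.} Extend $\psi_J$ arbitrarily outside $\Lambda$, and average over the horizontal translations that move a column of $\Lambda$ to the origin. Let $\omega'$ be a weak$^*$ limit point as $J\to\infty$. It satisfies (i).

Let $O$ be a local observable. All but a vanishing fraction of its translates are far from $B_0$ and from the boundary of $\Lambda$. For those translates $[H(\Lambda),O]=[H_0+\e W,O]$. The form $\mathcal Q$ of $H(\Lambda)-E'$ is nonnegative on the vectors supported on $\{\dd_0(B_0)\le10\delta\}$, and $O$ preserves this space. We have
\[
\av{\psi_J,O^*[H(\Lambda),O]\psi_J}=\mathcal Q(O\psi_J,O\psi_J)-\mathcal Q(O^*O\psi_J,\psi_J).
\]
The operator $O^*O$ is a linear combination of two local unitaries, and each of them changes the energy by a bounded amount. By Schwarz' inequality the last term is $O(J^{-1/2})$. Hence $\omega'$ is a ground state of $H_0+\e W$.

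Total variation distance is lower semicontinuous under weak convergence on $\{0,\dots,2S\}^\Z$. So the law of a column under $\omega'$ satisfies \eqref{law}. In particular the event $F$ that column $0$ belongs to $\Omega$ has probability at least $1-C_1\delta^{1/2}$. By \eqref{apriori}, almost surely only finitely many bonds between two adjacent columns are active. So, up to a null set, $F$ is the event that every column belongs to $\Omega$.

The event $F$ does not depend on any finite set of sites. In the GNS representation its indicator therefore commutes with all observables, and $\omega=\omega'(\,\cdot\mid F)$ is a state dominated by a multiple of $\omega'$. The ground states form a face of the state space \cite[Theorem 5.3.37]{BR}, so $\omega$ is a ground state. It satisfies (i) and (ii). Its column law is within $2C_1\delta^{1/2}$ of $\theta_{\mu_*}$, and choosing $\delta$ small gives (iii). \qed

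\section{Two--body and generic perturbations}

We prove Proposition \ref{appl}, starting with (b). Put $\lambda=-\log q$, $t_z=\tanh\lambda(\mu-z)$ and $s_z=1/\cosh\lambda(\mu-z)$. In the flat interface at height $\mu$, a spin on level $z$ has mean $St_z$ along the third axis. Its transverse mean has modulus $Ss_z$ and a direction that does not depend on the site. Also $\av{(S^3)^2}-S^2=-S(S-\frac12)s_z^2$. For $j\ne0$,
\[
s_zs_{z+j}=\frac{t_z-t_{z+j}}{\sinh\lambda j},\qquad 1-t_zt_{z+j}=\frac{t_z-t_{z+j}}{\tanh\lambda j}.
\]
These expressions telescope, so pairs of sites on different levels contribute a constant to $V$. Hence
\[
V(\mu)=\mathrm{const}+J\,F(\mu),\qquad F(\mu)=\sum_{z\in\Z}\cosh^{-2}\lambda(\mu-z).
\]

The function $F$ is elliptic, with periods $1$ and $i\pi/\lambda$, and it has one double pole, at $i\pi/2\lambda$. Its derivative has exactly three zeros, which differ from the pole by half periods. The real ones are $0$ and $\frac12$. The Fourier coefficients of $F$ are positive, so its maximum is at $0$. Thus $F$ is even and strictly decreasing on $[0,\frac12]$, and (b) follows.

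For (a), note that $\Phi\mapsto\min_\mu V_\Phi(\mu)$ is concave, and hence differentiable almost everywhere. At a point of differentiability, all the minimizers $\mu$ define the same linear functional $\Phi'\mapsto V_{\Phi'}(\mu)$. It remains to check that these functionals separate the points of $\R/\Z$.

Since $l\ge2$, the support contains three sites $x,x',x''$ on one level. The operators $S^2-S^3_xS^3_{x'}$ and $S^3_{x''}(S^2-S^3_xS^3_{x'})$ satisfy (A1). Their potentials are nonzero multiples of $F$ and of $F'$. By the previous paragraph, the pair $(F,F')$ is injective on $\R/\Z$. \qed

\end{document}
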